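\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\be}{\mathbf e}
\newcommand{\bU}{\mathbf U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sM}{\mathsf M}
\newcommand{\ep}{\varepsilon}

\title[Boltzmann equation in a strong magnetic field]
{On the global regularity of the periodic Boltzmann equation with large data in a strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
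We prove that the hard-sphere Boltzmann equation on the three-dimensional torus, with a constant external magnetic field, has a unique global smooth solution for every non-negative Schwartz datum, provided that the field is strong enough and its direction is taken from a set of lattice directions of density one. No smallness or symmetry is required of the datum. The gas is isolated: there is no wall and no background medium, and the collision operator is not modified. For field strength $B$ the solution converges to the Maxwellian at the rate $\exp(-ct/B^4)$. The main new ingredient is the nonlinear stability of the Maxwellian in a neighbourhood which does not shrink as $B\to\infty$, although the dissipation across the field degenerates.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a gas of charged hard spheres in a constant external magnetic field of strength $B\geq1$ and direction $\be\in S^2$. Its distribution function solves
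\begin{equation}\label{E}
\left\{
\begin{aligned}
&\cT_BF:=\partial_tF+v\cdot\nabla_xF+B(v\times\be)\cdot\nabla_vF=Q(F,F),\\
&F(0,x,v)=F_0(x,v)
\end{aligned}
\right.
\end{equation}
for $x\in\T^3=(\R/2\pi\Z)^3$ and $v\in\R^3$. Here $Q(f,g)=Q^+(f,g)-f\nu_g$, with
\[
Q^+(f,g)=\int_{\R^3}\int_{S^2}|v-v_*|f(v')g(v_*')\,d\sigma dv_*,\qquad
\nu_g=\int_{\R^3}|v-v_*|g(v_*)\,dv_*.
\]
The measure $d\sigma$ has total mass one, and
\[
v'=\tfrac12(v+v_*+|v-v_*|\sigma),\qquad v_*'=\tfrac12(v+v_*-|v-v_*|\sigma).
\]
Note that $Q^+$ is symmetric. Solutions are understood in the mild sense, that is, along characteristics.

If $\ddot\xi=B\dot\xi\times\be$, the map
\begin{equation}\label{sym}
F\mapsto F(t,x+\xi(t),v+\dot\xi(t))
\end{equation}
takes solutions to solutions. So does $F\mapsto\lambda^3F(t/\lambda,x,\lambda v)$, with $B$ replaced by $B/\lambda$. For non-zero data it is therefore no restriction to assume that
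\begin{equation}\label{norm}
\iint(F_0-\mu)(1,v,|v|^2)\,dxdv=0,\qquad \mu=\bar\rho\,(2\pi)^{-3/2}e^{-|v|^2/2},
\end{equation}
for some $\bar\rho>0$. This condition is preserved in time. All constants may depend on $\bar\rho$.

\subsection{Short review}
Whether large smooth data for hard spheres in three dimensions give global smooth solutions is a basic open question. DiPerna and Lions~\cite{DL89} constructed global renormalized solutions, and a recent preprint~\cite{OAI26} shows that these need not be unique for rough data. Global strong solutions are known near a Maxwellian~\cite{Uka74,Guo02}, near a homogeneous state~\cite{AEP87,GMM17}, for large amplitude with small relative entropy~\cite{DHWY17}, and near vacuum in the whole space (see~\cite{IS84}, and~\cite{CDP21,HJ23} for other kernels). For general data there are conditional theorems such as~\cite{HJKLP26}. Blow-up occurs for some kernels harder than hard spheres~\cite{JSWZZ26}.

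More is known when $F$ depends on one space variable. Large data were treated for truncated kernels in~\cite{Cer92,BCP06,Wyn23}. Very recently Zhu~\cite{Zhu26} proved global well-posedness for hard spheres, with a bound that grows exponentially in time. This is the closest earlier work, and we use three of its estimates.

For viscous fluids, Babin, Mahalov and Nicolaenko~\cite{BMN99} showed that fast rotation gives global regularity for large periodic three-dimensional data. The Lorentz force has the same form as the Coriolis force, so one may ask for a kinetic counterpart. Strong field limits have been studied for linear collision operators~\cite{BE10,BG12}, but we know of no global regularity theorem for~\eqref{E} with large data.

\subsection{Main results}
Let $\sS$ be the space of smooth functions on $\T^3\times\R^3$ all of whose derivatives decay rapidly in $v$. We write $\lr v=(1+|v|^2)^{1/2}$, $H=H^2(\T^3)$, and
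\[
\|f\|_k=\sup\lr v^k|f|,\qquad \|f\|_{k,H}=\sup_v\lr v^k\|f(\cdot,v)\|_H,\qquad
\rho_j[f]=\int\lr v^jf\,dv.
\]
Throughout, $\be=p/|p|$ with $p\in\Z^3\setminus\{0\}$, so that the field lines are closed. Put
\[
\mathcal P=\big\{p\neq0:\ n\cdot p\ne0\ \text{ for all } n\in\Z^3 \text{ with } 0<|n|<|p|^{1/4}\big\}.
\]
At most $CR^{11/4}$ lattice points with $|p|\le R$ lie outside $\mathcal P$. Thus $\mathcal P$ has density one in $\Z^3$, and its directions are dense in $S^2$.

\begin{thm}\label{T1}
Let $0\le F_0\in\sS$ satisfy~\eqref{norm}. For all but finitely many $p\in\mathcal P$ there is $B_0=B_0(F_0,p)$ such that, for every $B\ge B_0$, problem~\eqref{E} has a unique global non-negative solution $F\in C([0,\infty);\sS)$. Moreover
\begin{equation}\label{decay}
\int\lr v^3\|F(t,\cdot,v)-\mu(v)\|_H\,dv\le Ce^{-ct/B^4},
\end{equation}
where $C,c>0$ do not depend on $B$.
\end{thm}

The direction enters only through the average along field lines,
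\[
A_pu(x)=\frac1{2\pi}\int_0^{2\pi}u(x+sp)\,ds.
\]
Theorem~\ref{T1} is a consequence of the following statement, which applies to every lattice direction.

\begin{thm}\label{T2}
There is $\delta_1>0$ with the following property. Let $p\neq0$, let $0\le F_0\in\sS$ satisfy~\eqref{norm}, and suppose that
\begin{equation}\label{avg}
\Big\|A_p\int(F_0-\mu)(1,v,|v|^2)\,dv\Big\|_H\le\delta_1|p|^{-3}.
\end{equation}
Then the conclusion of Theorem~\ref{T1} holds for all sufficiently large $B$.
\end{thm}

As $B\to\infty$, problem~\eqref{E} reduces on bounded time intervals to a one-dimensional Boltzmann equation on each field line. This does not give global existence, for two reasons. First, the known one-dimensional bound grows in time. We replace it by a uniform one. Second, mass, momentum and energy are conserved on each line in the limit, so the limit equation does not lead to a global Maxwellian. The remaining variations are damped only by transport across the field, at the rate $B^{-2}$ for velocity and temperature and $B^{-4}$ for density. The latter rate is familiar in plasma physics~\cite{LR56}. A perturbation argument based only on the spectral gap would need smallness of order $B^{-4}$, which is not available. The next theorem removes this obstacle.

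\begin{thm}\label{T3}
There are $\delta_0,c,C>0$, independent of $p\neq0$ and $B\ge1$, with the following property. If $0\le F_0\in\sS$ satisfies~\eqref{norm} and $\delta:=\|F_0-\mu\|_{12,H}\le\delta_0|p|^{-3}$, then the solution of~\eqref{E} is global in $\sS$, and
\[
\int\lr v^3\|F(t,\cdot,v)-\mu(v)\|_H\,dv\le C|p|\delta\exp\big(-ct|p|^{-2}B^{-4}\big).
\]
\end{thm}

We point out the limits of these results. The threshold $B_0$ is not explicit, and the excluded directions depend on the datum. The field created by the gas is not part of the model. Nothing is claimed for large data when $B=0$, or for a prescribed irrational direction.

\subsection{Organization of the paper}
Section 2 contains pointwise estimates of the gain term and a local theory uniform in $B$. In Section 3 we prove uniform bounds and convergence for the equation along the field lines. Section 4 proves Theorem~\ref{T3}. In Section 5 we return to large data and prove Theorems~\ref{T2} and~\ref{T1}.

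\section{The gain term and local solutions}

\subsection{Pointwise estimates}
We use Carleman's representation
\begin{equation}\label{Carl}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(u)}{|u-v|}\int_{E}g(u_*)\,dA(u_*)\,du,\qquad E=v+(u-v)^\perp.
\end{equation}
On $E$ we have $\lr u^2+\lr{u_*}^2\ge\lr v^2$, by conservation of energy. For any plane $E$ and any $a>0$,
\begin{equation}\label{plane}
\int_{E\cap\{\lr{u_*}\ge a\}}\lr{u_*}^{-k}dA\le\frac{2\pi}{k-2}\,a^{2-k}.
\end{equation}
The first estimate below is a bilinear variant of~\cite[Lemma 4.1]{Zhu26}.

\begin{lem}\label{L:gain}
There is a positive bilinear operator $Q^\flat$ with $Q^+(f,g)=Q^\flat(f,g)+Q^\flat(g,f)$ such that, for $k\ge12$ and non-negative functions $f,g$ of $v$,
\begin{equation}\label{g1}
2\lr v^kQ^\flat(f,g)\le\|g\|_k\big(\tfrac12\nu_f+C\rho_2[f]\big).
\end{equation}
In particular $\|Q(f,g)\|_{k-1}\le C\|f\|_k\|g\|_k$. Furthermore,
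\begin{align}
Q^+(f,f)&\le C\lr v\|f\|_k^{8/9}\rho_0[f]^{10/9},\label{g2}\\
\|Q^+(\sqrt\mu f,g)\|_{k-1}&\le C\|f\|_{L^2}\|g\|_k.\label{g3}
\end{align}
\end{lem}

\begin{proof}
Call $u$ large if $2\lr u^2\ge\lr v^2$. At least one of $u,u_*$ in~\eqref{Carl} is large. Let $Q^\flat$ be the part of~\eqref{Carl} where either $u$ is not large, or both are large and $|u_*-v|\le|u-v|$. The substitution $\sigma\to-\sigma$ exchanges this set with its complement, which gives the decomposition.

If both are large, the inner integral is at most $C|u-v|^2\lr v^{-k}\|g\|_k$, and $|u-v|\le C\lr u$. If $u$ is not large, then $|u-v|\ge\lr v/4$, and we use~\eqref{plane} with $a^2=\lr v^2-\lr u^2$. The contribution to the left side of~\eqref{g1} is then at most
\[
\frac4{k-2}\|g\|_k\int f(u)\frac{\lr v^2+C\lr u^2}{|u-v|}\,du.
\]
Since $\lr v^2\le\frac54|u-v|^2+5\lr u^2$, this proves~\eqref{g1}.

The same case distinction shows that the inner integral in~\eqref{Carl} never exceeds $C\|g\|_k\lr v^{2-k}\lr u^{k-2}$. The Cauchy--Schwarz inequality in $u$ then gives~\eqref{g3}.

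For~\eqref{g2}, fix $r>0$. By symmetry, the part of~\eqref{Carl} in which the nearer of $u,u_*$ lies within distance $r$ of $v$ is at most $2r\|f\|_k\rho_0[f]$. The rest equals $\pi^{-1}\int_{S^2}\phi\,I\phi$, where $\phi(\omega)=\int_r^\infty f(v+s\omega)s\,ds$ and $I\phi(\omega)$ is the integral of $\phi$ over the great circle orthogonal to $\omega$. The kernel of $I^*I$ is $2/|\omega\times\omega'|$. Hence $\|I\phi\|_{L^2}^2\le C\|\phi\|_{L^1}^{3/2}\|\phi\|_{L^\infty}^{1/2}$, and
\[
\int\phi\,I\phi\le C\|\phi\|_{L^1}^{5/4}\|\phi\|_{L^\infty}^{3/4}\le C(\rho_0[f]/r)^{5/4}(\lr v\|f\|_k)^{3/4}.
\]
Take $r=(\rho_0[f]/\|f\|_k)^{1/9}$.
\end{proof}

\subsection{Local theory}
Let $\cT$ be either $\cT_B$ or
\[
\cT_\infty=\partial_t+(v\cdot\be)\,\be\cdot\nabla_x.
\]
Both flows preserve $|v|$ and Lebesgue measure, and for fixed $v$ they act on $x$ by translation.

\begin{lem}\label{L:local}
Let $k\ge12$. The constants below do not depend on $B$.

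{\rm(a)} Let $F,G\ge0$ and $\|F\|_{k+1}+\|G\|_{k+1}\le K$ on $[0,T]$. If $\|h\|_k$ is bounded on $[0,T]$ and
\[
\cT h+\nu_Fh=2Q^\flat(F,h)+2Q^\flat(h,G)-\nu_hG+\Sigma,
\]
then $\|h(t)\|_k\le Ce^{CKt}\big(\|h(0)\|_k+\int_0^t\|\Sigma\|_k\big)$.

{\rm(b)} For $0\le F_0\in\sS$, the equation $\cT F=Q(F,F)$ has a maximal non-negative solution with values in $\sS$. If $\rho_2[F]\le A$ on $[0,T)$ with $T<\infty$, the solution continues past $T$. Its seminorms on $[0,T]$ are then bounded in terms of $A$, $T$ and $F_0$.

{\rm(c)} Any solution $\tilde F$ with the same datum, of either sign, for which $\rho_3[|\tilde F|]$ is bounded, coincides with $F$ while both exist.
\end{lem}

\begin{proof}
(a) Apply~\eqref{g1} with exponent $k$ to the first term on the right and with exponent $k+1$ to the second. After multiplication by $\lr v^k$, the right side is at most $(\frac12\nu_F+CK)\|h\|_k+\|\Sigma\|_k$. Integrate along a characteristic with the factor $\exp(-\int\nu_F)$. For $N(t)=\sup_{s\le t}\|h(s)\|_k$ we get
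\[
N(t)\le N(0)+\tfrac12N(t)+\int_0^t(CKN+\|\Sigma\|_k)\,ds,
\]
and Gronwall's lemma applies.

(b) The truncated equations $\cT F=1_{|v|\le n}Q(F,F)$ have local non-negative solutions, by Picard iteration in exponential form. The argument of (a) gives
\[
\|F(t)\|_k\le2\|F_0\|_k\exp\Big(C\int_0^t\|\rho_2[F]\|_{L^\infty}ds\Big).
\]
So they exist for a time $c/\|F_0\|_{12}$ and are bounded in every weight, uniformly in $n$. The difference of two solutions satisfies the equation in (a), and the truncation produces an error $O(1/n)$ in every weight. Hence they converge, and the limit obeys the same bound.

The translations~\eqref{sym} form a six-parameter group of symmetries whose generators span all derivatives in $(x,v)$. For $\cT_\infty$ one uses Galilean translations instead. A derivative of $F$ along these generators satisfies the equation in (a) with $G=F$, where $\Sigma$ involves only derivatives of lower order. Induction on the order, applied to difference quotients, gives (b).

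(c) The difference $h=\tilde F-F$ solves $\cT h=2Q^+(F,h)-\nu_Fh-\nu_hF+Q(h,h)$. Multiply by $\lr v^2\operatorname{sgn}h$. By conservation of energy,
\[
\int\lr v^2\big(2Q^+(F,|h|)-\nu_F|h|\big)dv=\iint|v-v_*|\lr{v_*}^2F(v_*)|h(v)|\,dvdv_*.
\]
Thus the time derivative of $\int\rho_2[|h|]dx$ is at most $C\|\rho_3[F+|h|]\|_{L^\infty}\int\rho_2[|h|]dx$.
\end{proof}

Write $\nu=\nu_\mu$, which is comparable to $\lr v$, and $\cK h=2Q^+(\mu,h)-\mu\nu_h$. The linearization of $Q$ at $\mu$ is $\cK-\nu$.

\begin{lem}\label{L:tail}
There are $R,\lambda_1,C>0$, independent of $B$ and $p$, such that the equation $\cT h+\nu h=1_{|v|>R}\cK h+\Sigma$ is uniquely solvable, with
\[
e^{\lambda t}\|h(t)\|_{12}\le C\|h(0)\|_{12}+C\sup_{s\le t}e^{\lambda s}\|\Sigma(s)\|_{11},\qquad 0\le\lambda\le\lambda_1.
\]
The same holds for the norms $\|\cdot\|_{k,H}$.
\end{lem}

\begin{proof}
By~\eqref{g1}, $\lr v^{12}|\cK h|\le(\frac12\nu+C)\|h\|_{12}\le\frac34\nu\|h\|_{12}$ for $|v|>R$. The Duhamel map with factor $e^{-\nu(t-s)}$ is therefore a contraction in $\sup_te^{\lambda t}\|\cdot\|_{12}$ for small $\lambda$. For the second assertion, apply the same bounds to $v\mapsto\|h(t,\cdot,v)\|_H$.
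\end{proof}

\section{The equation along the field lines}

The restriction of a solution of $\cT_\infty g=Q(g,g)$ to a field line solves, after a rotation of the axes,
\begin{equation}\label{1D}
\partial_tg+v_1\partial_zg=Q(g,g),\qquad z\in\R/\ell\Z,\qquad\ell=2\pi|p|.
\end{equation}
In this section $p$ is fixed, solutions of~\eqref{1D} are non-negative, smooth and rapidly decaying, and constants may depend on $p$ and on the datum. Mass, momentum and energy are conserved, and $\iint(g\log(g/\mu)-g+\mu)$ does not increase. We quote the following.

\begin{prop}[{\cite[Theorem 1.1, Lemmas 3.2 and 4.1]{Zhu26}}]\label{P:Zhu}
Let $k>6$, and let the initial relative entropy be at most $H_0$. There are $C=C(k,H_0,\mu)$ and $\eta=\eta(k)\in(0,1)$ such that
\begin{gather}
\|g(t)\|_k\le\|g(0)\|_ke^{C(1+t)},\label{Z1}\\
\int_0^T\!\!\iiint|v-v_*|\,g^\sharp(v)g^\sharp(v_*)\,dvdv_*dzdt\le C(1+T),\label{Z2}\\
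\lr v^kQ^+(g,g)\le\|g\|_k\big((1-\eta)\nu_g+Cj\big),\label{Z3}
\end{gather}
where $g^\sharp=(g-e^{1+|v|^2/4}\mu)_+$ and $j(t,z,v)=\int_{\lr u\ge\eta\lr v}|u_1-v_1|g(t,z,u)\,du$.
\end{prop}

\subsection{Bounds uniform in time}

\begin{prop}\label{P:unif}
Every non-zero solution of~\eqref{1D} satisfies $\sup_{t\ge0}\|g(t)\|_k<\infty$ for all $k$.
\end{prop}

In Step 2 below we bound the solution by its gain term and use the kinetic dispersive estimate~\cite{CP96}. The resulting inequality is linear in a space-time norm, with a small coefficient. He and Jiang~\cite{HJ23} propagate a second Strichartz norm in this way near vacuum; here the small coefficient comes from the entropy. The angular average used in that step goes back to~\cite{BCP06}.

\begin{proof}
Fix $k\ge12$ and $T$, and let $K=1+\sup_{t\le T}\|g(t)\|_k$. No constant below depends on $T$. Put
\[
\rho=\rho_0[g],\qquad \mathcal R(t,z)=\int g\nu_g\,dv,\qquad \mathcal C(t)=\int\mathcal R\,dz.
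\]
The entropy bound makes $g(t)$ and $\rho(t)$ equi-integrable, uniformly in $t$. Applying~\eqref{Z2} from time $t$ and using the energy bound, we get
\begin{equation}\label{count}
\int_t^{t+1}\mathcal C(s)\,ds\le C.
\end{equation}

\emph{Step 1: damping.} We claim that along every characteristic $z(s)=z_0+sv_1$,
\begin{equation}\label{damp}
\exp\Big(-\int_s^t\nu_g(s',z(s'),v)\,ds'\Big)\le Ce^{-c(t-s)}.
\end{equation}
There are $R_1,d>0$, independent of $t$ and $v$, such that $E_0=\{(y,u):|u|\le R_1,\ |u_1-v_1|\ge d\}$ carries three quarters of the mass of $g(t)$. Let $t_1=t+\ell/d$ and
\[
\Phi(y,u)=\int_t^{t_1}\nu_g(s,y+(s-t)u_1,u)\,ds.
\]
The energy bound gives $\int_{E_0}\Phi\,dydu\le C$. By equi-integrability, $E_1=E_0\cap\{\Phi\le A\}$ carries half of the mass for some fixed $A$. On $E_1$ we have $g(s,y+(s-t)u_1,u)\ge e^{-A}g(t,y,u)$ for $t\le s\le t_1$. For fixed $u$, the point $z(s)-(s-t)u_1$ covers the circle with speed $|u_1-v_1|$. Hence
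\[
\int_t^{t_1}\nu_g(s,z(s),v)\,ds\ge\int_t^{t_1}\!\!\int|u_1-v_1|g(s,z(s),u)\,duds\ge e^{-A}\int_{E_1}g(t)\ge c.
\]
This proves~\eqref{damp}, and therefore
\begin{equation}\label{gainonly}
g(t,z,v)\le g(0,z-tv_1,v)+C\int_0^te^{-c(t-s)}Q^+(g,g)(s,z-(t-s)v_1,v)\,ds.
\end{equation}

\emph{Step 2: the density.} We show that for every $\theta>0$,
\begin{equation}\label{rho}
\sup_{t\le T}\|\rho(t)\|_{L^\infty}\le C_\theta K^\theta.
\end{equation}
Let $\tau=t-s$. For fixed $y,v,v_*$, the point $y+\tau v_1'$ is uniformly distributed under $d\sigma$ on an interval of length $\tau|v-v_*|$. Modulo $\ell$, its density is at most $(\tau|v-v_*|)^{-1}+\ell^{-1}$. It follows that
\[
\int Q^+(g,g)(s,z-\tau v_1,v)\,dv\le\frac{\mathcal C(s)}\ell+\int\Theta(y,z)\,dy,
\]
where $0\le\Theta(y,z)\le\rho(s,y)^2/\tau$ and $\int\Theta(y,z)\,dz\le\mathcal R(s,y)$. By the inequalities of Minkowski and H\"older, the last integral in the display has $L^3_z$ norm at most $\tau^{-2/3}\mathcal C^{1/3}\|\rho\|_{L^2}^{4/3}$. Now
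\[
\|\rho\|_{L^2}^2\le A\|\rho\|_{L^1}+\Big(\int_{\rho>A}\rho\Big)^{1/2}\|\rho\|_{L^3}^{3/2}.
\]
So equi-integrability gives $\|\rho\|_{L^2}^{4/3}\le C_\iota+\iota\|\rho\|_{L^3}$ for every $\iota>0$. With~\eqref{count} and~\eqref{gainonly} we obtain
\[
\|\rho(t)\|_{L^3}\le C+C\int_0^t\frac{e^{-c(t-s)}}{(t-s)^{2/3}}\,\mathcal C(s)^{1/3}\big(C_\iota+\iota\|\rho(s)\|_{L^3}\big)ds.
\]

Fix $q>3$, and let $Y<\infty$ be the supremum of the $L^q_tL^3_z$ norms of $\rho$ over subintervals of $[0,T]$ of length at most one. By~\eqref{count}, $\mathcal C^{1/3}$ is bounded in $L^3$ on such intervals. The Hardy--Littlewood--Sobolev inequality gives $Y\le C+C_q(C_\iota+\iota Y)$. Choosing $\iota$ small, we get $Y\le C_q$.

Now return to~\eqref{gainonly}. For $t-s<K^{-2}$ use $Q^+\le CK^2\lr v^{1-k}$. For the other times use $\Theta\le\rho^2/\tau$ and $\|\rho\|_{L^2}^2\le C\|\rho\|_{L^3}^{3/2}$. By H\"older's inequality in $s$,
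\[
\|\rho(t)\|_{L^\infty}\le C+C\int_0^{(t-K^{-2})_+}\frac{e^{-c(t-s)}}{t-s}\|\rho(s)\|_{L^3}^{3/2}ds\le C_qK^{3/q}.
\]
Since $q$ is arbitrary, \eqref{rho} follows.

\emph{Step 3: the flux of fast particles.} Let $\psi$ be the odd $\ell$-periodic function with $\psi'=\delta_0-1/\ell$. As in~\cite[Lemma 4.2]{Zhu26}, consider
\[
J(s)=\iint_{\lr u\ge\eta\lr v}\psi(y-z(s))\operatorname{sgn}(u_1-v_1)\,g(s,y,u)\,dudy.
\]
By~\eqref{1D},
\[
\Big|J'(s)-j(s,z(s),v)\Big|\le\frac1\ell\int j(s,y,v)\,dy+\frac12\iint_{\lr u\ge\eta\lr v}|Q(g,g)|\,dudy.
\]
The energy bound shows that $|J|$ and $\int j\,dy$ are at most $C/\lr v$. A collision contributing to the last term has an incoming particle with $\lr u\ge\eta\lr v/\sqrt2$. For the faster incoming particle $u$, the relative speed is thus at most $C\lr u^2/\lr v$. So the last term is at most $C\|\rho\|_{L^\infty}/\lr v$. On every subinterval of $[0,T]$ of length at most one we obtain
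\begin{equation}\label{flux}
\int j(s,z(s),v)\,ds\le C_\theta K^\theta/\lr v.
\end{equation}

\emph{Step 4: conclusion.} For $\lr v\ge K^{2\theta}$, integrate the equation with the factor $\exp(-\int\nu_g)$ and use~\eqref{Z3}, \eqref{damp} and~\eqref{flux}. This gives
\[
\lr v^kg\le C+(1-\eta)K+C_\theta K^{1-\theta}.
\]
For $\lr v\le K^{2\theta}$, \eqref{gainonly}, \eqref{g2} and~\eqref{rho} give
\[
\lr v^kg\le C+C_\theta K^{8/9+(2k+4)\theta}.
\]
Taking $(2k+4)\theta<1/9$, we conclude that $K\le C$.
\end{proof}

\subsection{Convergence on the field lines}
We need two more known results for hard spheres in a periodic box without external field. Both apply to~\eqref{1D}, whose solutions are periodic solutions independent of two variables.

The first is due to Lions~\cite{Lio94}. For a solution with finite mass, energy and entropy satisfying the entropy inequality, every sequence $t_n\to\infty$ has a subsequence along which the solution converges strongly in $L^1$ to a Maxwellian independent of $x$.

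The second is due to Gualdani, Mischler and Mouhot~\cite[Theorem 4.2]{GMM17}. For $k>5$, the semigroup of the equation linearized at $\mu$ decays exponentially in $\|\cdot\|_k$ on functions with zero total mass, momentum and energy. The size of the box and the density $\bar\rho$ affect only the constants.

\begin{prop}\label{P:limit}
Let $0\le F_0\in\sS$ and $A_p\rho_0[F_0]>0$ on $\T^3$. Let $\sM(x,v)$ be the Maxwellian with moments $A_p\int F_0(1,v,|v|^2)dv$. Then the solution of $\cT_\infty g=Q(g,g)$, $g(0)=F_0$, is global in $\sS$, and
\[
\|g(t)-\sM\|_{12,H}\to0\qquad\text{as }t\to\infty.
\]
\end{prop}

\begin{proof}
The bound~\eqref{Z1} is uniform over the field lines, so $g$ is global by Lemma~\ref{L:local}. Let $r=g-\sM$. Since $A_p$ commutes with $\partial_x$, every $\partial_x^\alpha r$ has zero mass, momentum and energy on each line.

\emph{Step 1: one line.} Fix a line, on which $\sM$ equals a constant Maxwellian $M_0$. By Proposition~\ref{P:unif}, the conserved moments pass to the limit in Lions' theorem. Hence $r(t)\to0$ in $L^1$ on this line. We have
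\[
\partial_tr+v_1\partial_zr+\nu_{M_0}r=\Sigma:=Q^+(r,g+M_0)-\nu_rg.
\]
By~\eqref{Carl}, the Cauchy--Schwarz inequality and the uniform bounds, $|\Sigma|\le C\rho_0[|r|]^{1/2}$. Also $|\Sigma|\le C\lr v^{-8}$, so
\begin{equation}\label{Sig}
|\Sigma|\le C\lr v^{-4}\rho_0[|r|]^{1/4}.
\end{equation}
Integrating first in $(v_2,v_3)$ and then using H\"older's inequality in $v_1$, we find
\[
\int|\Sigma|(s,z-\tau v_1,v)\,dv\le C(1+\tau^{-1})^{1/4}\|r(s)\|_{L^1}^{1/4}.
\]
Since $\nu_{M_0}\ge c$, Duhamel's formula gives $\rho_0[|r|]\to0$ uniformly in $z$. A second application, with~\eqref{Sig}, gives $r\to0$ uniformly in $(z,v)$. As $\|r\|_{13}$ is bounded, $\|r(t)\|_{12}\to0$ on the line.

\emph{Step 2: nearby lines and derivatives.} After a Galilean transformation and a scaling, $M_0$ has the form of $\mu$ in~\eqref{norm}; define $\nu$ and $\cK$ with $M_0$. Suppose that $h$ has zero mass, momentum and energy on a line and solves $\cT_\infty h+\nu h=\cK h+\Sigma$ there. We claim that for some $\lambda>0$,
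\begin{equation}\label{LE}
e^{\lambda t}\|h(t)\|_{12}\le Ce^{\lambda t_0}\|h(t_0)\|_{12}+C\sup_{t_0\le s\le t}e^{\lambda s}\|\Sigma(s)\|_{11}.
\end{equation}
Indeed, let $h_1$ be given by Lemma~\ref{L:tail}, with datum $h(t_0)$ and source $\Sigma$. Then $h-h_1$ solves the linearized equation with zero datum and source $1_{|v|\le R}\cK h_1$. Subtract the conserved part from $h_1$ and from $h-h_1$, and apply~\cite{GMM17} to the latter. This gives~\eqref{LE}.

By Step 1 and continuity in $x$, there is $t_0$ such that $\|r(t_0)\|_{12}+\|\sM-M_0\|_{12}$ is as small as we please on all lines near the given one. On these lines $r$ satisfies the above equation with
\[
\|\Sigma\|_{11}\le C\big(\|\sM-M_0\|_{12}+\|r\|_{12}\big)\|r\|_{12}.
\]
By~\eqref{LE} and a continuity argument, $\|r(t)\|_{12}$ stays small and is $O(e^{-\lambda t})$.

For $\partial_x^\alpha r$, the source is bounded by the same small factor times $\|\partial_x^\alpha r\|_{12}$, plus terms which contain a lower order derivative of $r$. By induction, $\|\partial_x^\alpha r(t)\|_{12}=O(e^{-\lambda t})$ for $|\alpha|\le2$ on these lines. Finitely many such neighbourhoods cover $\T^3$.
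\end{proof}

\section{Stability uniform in the field}

In this section all constants are independent of $p$ and $B$. We put $\ep=1/B$ and $\ell=2\pi|p|$, and write $\|u\|^2=\sum_n\lr n^4|\hat u(n)|^2$ for the norm of the algebra $H$. The norm of $L^2_v(H)$ is denoted by $\tn\cdot$. We set $\tn f_\pm=\tn{\lr v^{\pm1/2}f}$, and $|u|_\pm=\|\lr v^{\pm1/2}u\|_{L^2_v}$ for functions of $v$ alone.

Let $Lf=\mu^{-1/2}(\nu-\cK)(\sqrt\mu f)$, and let $\Gamma$ be the symmetric bilinear operator with $\Gamma(f,f)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu f)$. Let $P$ be the orthogonal projection onto $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt\mu$. We recall the classical facts (see~\cite{Guo02}) that $PL=P\Gamma=0$ and
\begin{equation}\label{LG}
\begin{gathered}
(Lf,f)\ge c\tn{(I-P)f}_+^2,\qquad \tn{Lf}_-\le C\tn{(I-P)f}_+,\\
\tn{\Gamma(f,g)}_-\le C\big(\tn f\,\tn g_++\tn f_+\tn g\big).
\end{gathered}
\end{equation}

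\subsection{The polynomial tail}
Following Caflisch~\cite{Caf80}, we look for $F=\mu+W+\sqrt\mu f$, where
\begin{equation}\label{sys}
\begin{aligned}
\cT_BW+\nu W&=1_{|v|>R}\cK W+Q(W,W)+2Q^+(\sqrt\mu f,W)-\nu_{\sqrt\mu f}W,\\
\cT_Bf+Lf&=\Gamma(f,f)+\Sigma,\qquad \Sigma=\mu^{-1/2}1_{|v|\le R}\cK W-\nu_Wf,
\end{aligned}
\end{equation}
with $W(0)=F_0-\mu$ and $f(0)=0$. Put $\vartheta(t)=\|W(t)\|_{12,H}$. By Lemma~\ref{L:gain}, the quadratic terms in the first equation are at most $C\vartheta(\vartheta+\tn f)$ in $\|\cdot\|_{11,H}$. Also
\begin{equation}\label{src}
\tn\Sigma_-\le C\vartheta(1+\tn f_+).
\end{equation}

The linear part of~\eqref{sys} is triangular. Lemma~\ref{L:tail}, the energy estimate for $\cT_B+L$ and the contraction principle thus give a solution on any interval $[t_0,t_0+1]$, with
\begin{equation}\label{loc}
\sup(\vartheta+\tn f)+\Big(\int\tn f_+^2dt\Big)^{1/2}\le C\big(\vartheta(t_0)+\tn{f(t_0)}\big),
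\end{equation}
whenever the right side is small enough. As long as $\vartheta+\tn f$ stays small, Lemma~\ref{L:tail} gives
\begin{equation}\label{theta}
\vartheta(t)\le C\delta e^{-\lambda_1t}.
\end{equation}

\subsection{The nonlinear terms in guiding centre variables}
Let $O_t$ be the rotation defined by $\frac d{dt}O_tw=BO_tw\times\be$ and $O_0=I$. In the variables $(x+\ep v\times\be,\ w=O_t^{-1}v)$ the operator $\cT_B$ becomes $\cT_\infty$. This change of variables preserves all our norms, and we keep the letters $x,f,\Sigma$. Since $Q$ commutes with rotations, the second equation of~\eqref{sys} becomes
\begin{equation}\label{feq}
\cT_\infty f=S^{-1}\cQ+\Sigma,\qquad \cQ=-LSf+\Gamma(Sf,Sf),
\end{equation}
where $Sf(t,x,w)=f(t,x+\ep O_tw\times\be,w)$. On the Fourier mode $n$, the isometry $S$ is multiplication by $e^{i\kappa_t\cdot w}$, with
\[
\kappa_t=\ep O_t^{-1}(\be\times n).
\]

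The quadratic term in~\eqref{feq} is not controlled by the dissipation. To remove its main part we subtract a local Maxwellian, as in~\cite{LYY04}, but we do so in the new variables and after averaging along the field. Let
\[
m=A_p\int(1,w,|w|^2)\sqrt\mu f\,dw,\qquad
M=(1+a)\,\mu\,\frac{e^{b\cdot w+\gamma|w|^2}}{Z(\beta)},\qquad\beta=(b,\gamma),
\]
where $Z(\beta)=\bar\rho^{-1}\int\mu e^{b\cdot w+\gamma|w|^2}dw$. We choose $U=(a,\beta)$ so that $M-\mu$ has moments $m$. For small $\tn f$, the inverse function theorem shows that $U$ is an analytic function of $m$, and it is constant along field lines. Define $\bU$, $N$, $r$ and $h$ by
\begin{gather*}
\bU=\big(a+b\cdot w+\gamma(|w|^2-3)\big)\sqrt\mu,\qquad M=\mu+\sqrt\mu\,(\bU+N),\\
f=\bU+N+r,\qquad h=\bU+r.
\end{gather*}
Then $A_pPr=0$. The function $N=N(U)$ vanishes to second order at $U=0$, and
\begin{equation}\label{Nmass}
\int N(U)\sqrt\mu\,dw=0\qquad\text{for all }U.
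\end{equation}
In particular $\tn h$ is comparable to $\tn f$, and $\|U\|\le C\tn h$.

Let $\Lambda$ be the Fourier multiplier $\Lambda(n)=\min(1,\ep\lr n)$. We shall use two measures of dissipation:
\[
X=\tn{(I-P)Sh}_+,\qquad \cD^2=\tn r_+^2+\|\Lambda\beta\|^2+\|\Lambda^2a\|^2.
\]
By Taylor's formula, using $(\kappa_t\cdot w)\sqrt\mu\in\ker L$,
\begin{equation}\label{Tay}
\big|(I-P)e^{i\kappa_t\cdot w}\hat\bU(n)\big|_+\le C\big(\Lambda(n)|\hat\beta(n)|+\Lambda(n)^2|\hat a(n)|\big).
\end{equation}
It follows that
\begin{equation}\label{comp}
X+\ep^2\tn h\le C\cD,\qquad \cD\le C(X+\tn h),\qquad \tn f_++\tn h_+\le C(\tn h+\cD).
\end{equation}

We need two product estimates:
\begin{gather}
\|\Lambda^i(uu')\|\le C\big(\|\Lambda^iu\|\|u'\|+\|u\|\|\Lambda^iu'\|\big),\qquad i=1,2,\label{P1}\\
\|\Lambda^{-1}(uu')\|\le C\|u\|\|\Lambda^{-1}u'\|.\label{P2}
\end{gather}
The first follows from $\Lambda(n+n')\le\Lambda(n)+\Lambda(n')$. The second holds because $\|\Lambda^{-1}u\|$ is comparable to $\|u\|_{H^2}+\ep^{-1}\|u\|_{H^1}$, and $H^2\cdot H^1\subset H^1$.

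\begin{lem}\label{L:null}
If $\tn f$ is small, then
\begin{equation}\label{heq}
\cT_\infty h+S^{-1}LSh=\mathcal F:=S^{-1}\cG-N_1+\Sigma_1,
\end{equation}
where $P\cG=0$, $\int N_1\sqrt\mu\,dw=0$, and
\[
\tn\cG_-+\tn{\Lambda^{-1}N_1}\le C\tn h\,\cD,\qquad \tn{\Sigma_1}_-\le C\vartheta(1+\cD).
\]
\end{lem}

\begin{proof}
Put $\cG=\cQ+LSh$. Since $h=f-N$ and $N$ is constant along field lines, the left side of~\eqref{heq} equals $S^{-1}\cG+\Sigma-\partial_tN$.

\emph{The term $\cG$.} We have
\[
\cG=\cG_0+2\Gamma(S(\bU+N),Sr)+\Gamma(Sr,Sr),\qquad \cG_0=\mu^{-1/2}Q(SM,SM)+LS\bU.
\]
By~\eqref{LG}, the two terms containing $r$ obey the required bound.

To treat $\cG_0$, write $M=\mu e^\phi$ and $\bU=\sqrt\mu\,\phi_0$. For a function $\psi(x,w)$ put
\[
[\psi]=S\psi(w')+S\psi(w_*')-S\psi(w)-S\psi(w_*),\qquad \Omega=\lr w+\lr{w_*}.
\]
If $\psi=u(x)$, the symbol of $u\mapsto[u]$ is
\[
e^{i\kappa_t\cdot w'}+e^{i\kappa_t\cdot w_*'}-e^{i\kappa_t\cdot w}-e^{i\kappa_t\cdot w_*}.
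\]
Its terms of order zero and one in $\kappa_t$ cancel, by conservation of mass and momentum. So it is $O(\Omega^2\Lambda^2)$. If $\psi=u(x)w_i$ or $\psi=u(x)|w|^2$, the term of order zero cancels, and the symbol is $O(\Omega^3\Lambda)$. Hence
\[
\|[\phi_0]\|\le C\Omega^3\cD.
\]
Next,
\[
\phi-\phi_0=\big(\log(1+a)-a\big)+\big(3\gamma-\log Z(\beta)\big)
\]
does not depend on $w$. The first bracket depends only on $a$, the second only on $\beta$, and both vanish to second order. Expanding them in power series and using~\eqref{P1}, we get
\[
\|[\phi-\phi_0]\|\le C\Omega^2\|U\|\big(\|\Lambda^2a\|+\|\Lambda\beta\|\big)\le C\Omega^2\|U\|\cD.
\]
With $\Phi=S\phi(w)+S\phi(w_*)$, we have
\[
\sqrt\mu\,\cG_0=\iint|w-w_*|\mu(w)\mu(w_*)\Big\{[\phi]\int_0^1\big(e^{\Phi+s[\phi]}-1\big)ds+[\phi-\phi_0]\Big\}d\sigma dw_*.
\]
The expression in braces has norm at most $C\|U\|\cD\,\Omega^5e^{C\|U\|\Omega^2}$. For small $\|U\|$ the Gaussian factors dominate, and $\tn{\cG_0}_-\le C\|U\|\cD$. This proves the bound on $\cG$. With~\eqref{LG} and~\eqref{comp} it also gives $\tn\cQ_-\le C\cD$.

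\emph{The term $\partial_tN$.} The transport term in~\eqref{feq} has zero average along field lines, and $P\cQ=0$. So $\partial_tm=m_1+m_2$, where
\[
m_1=A_p\int(1,w,|w|^2)\sqrt\mu\,(S^{-1}-I)\cQ\,dw,\qquad\|m_2\|\le C\tn\Sigma_-.
\]
Since $|e^{-i\kappa_t\cdot w}-1|\le2\Lambda\lr w$, we have $\|\Lambda^{-1}m_1\|\le C\cD$.

Regard $N$ as a function of $m$, and put $N_i=N'(m)m_i$ for $i=1,2$. We have $\|N'(m)(\cdot,w)\|\le C\|U\|\mu^{1/4}$. The bound on $N_1$ now follows from~\eqref{P2}, and $\int N_1\sqrt\mu\,dw=0$ follows from~\eqref{Nmass}. Finally $\Sigma_1=\Sigma-N_2$ is bounded by~\eqref{src} and~\eqref{comp}.
\end{proof}

Take the inner product of~\eqref{heq} with $h$. Since $P\cG=0$,
\[
|(S^{-1}\cG,h)|\le\tn\cG_-X.
\]
Since $N_1$ is orthogonal to the density part $a\sqrt\mu$ of $\bU$,
\[
|(N_1,h)|\le\tn{N_1}\,\tn r+C\tn{\Lambda^{-1}N_1}\,\|\Lambda\beta\|.
\]
This cancellation is essential, because $\cD$ controls $\Lambda^2a$ but not $\Lambda a$. We obtain
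\begin{equation}\label{energy}
\frac d{dt}\tn h^2+cX^2\le C(\tn h+\vartheta)\cD^2+C\vartheta(\tn h+\cD).
\end{equation}

\subsection{Recovering the dissipation}
It remains to bound $\cD$ by $X$ on average in time. Following an idea of Haraux~\cite{Har89}, we first do this for the flow without collisions.

For a complex function $u(w)$, let $a_u,\beta_u$ be the coefficients of $Pu$, defined as for $\bU$. For $n\in\Z^3\setminus\{0\}$ put
\[
d_n(u)=
\begin{cases}
|u|_-,&n\cdot p\ne0,\\
|(I-P)u|_-+\Lambda(n)|\beta_u|+\Lambda(n)^2|a_u|,&n\cdot p=0.
\end{cases}
\]

\begin{lem}\label{L:obs}
Let $u_t=e^{-it(n\cdot\be)(w\cdot\be)}u$. On every interval $J$ of length $\ell$,
\[
\int_Jd_n(u_t)^2dt\le C\int_J\big|(I-P)e^{i\kappa_t\cdot w}u_t\big|_-^2dt.
\]
\end{lem}

\begin{proof}
The quantity $d_n(u_t)$ does not depend on $t$. We first note that for every $\theta_0>0$,
\begin{equation}\label{two}
|u|_-\le C(\theta_0)\big(|(I-P)u|_-+|(I-P)e^{i\theta\cdot w}u|_-\big)\qquad\text{if }|\theta|\ge\theta_0.
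\end{equation}
It is enough to prove this for $u\in\ker L$. For such $u\neq0$ we have $e^{i\theta\cdot w}u\notin\ker L$ when $\theta\neq0$, and $Pe^{i\theta\cdot w}u\to0$ as $|\theta|\to\infty$. So~\eqref{two} follows by compactness.

If $n\cdot p\ne0$, the phases at times $t$ and $t+\ell/2$ differ by $\theta\cdot w$ with $|\theta\cdot\be|=\pi|n\cdot p|\ge\pi$. Then~\eqref{two} proves the lemma.

Let $n\cdot p=0$. Then $u_t=u$ and $\kappa_t=\kappa\omega$, where $\kappa=\ep|n|$ and $\omega$ turns uniformly on the unit circle of $\be^\perp$. The period is $2\pi\ep\le\ell$, and $\Lambda(n)$ is comparable to $\min(1,\kappa)$. It suffices to show that $d:=d_n(u)\le Co$, where $o^2$ is the mean over $\omega$ of $|(I-P)e^{i\kappa\omega\cdot w}u|_-^2$. For $\kappa\ge\kappa_0$ this follows from~\eqref{two}, applied to $\omega$ and $-\omega$.

For $\kappa<\kappa_0$ write $u=a_u\sqrt\mu+u'+u''$, where $u''=(I-P)u$. In the Hilbert norm $\|\lr w^{-2}\cdot\|_{L^2}$ we have
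\[
(I-P)e^{i\kappa\omega\cdot w}u=u''+i\kappa(I-P)\big((\omega\cdot w)u'\big)-\frac{\kappa^2a_u}2(I-P)\big((\omega\cdot w)^2\sqrt\mu\big)+O(\kappa d).
\]
Expand in a Fourier series in the angle of $\omega$. The first term is constant. The second consists of the harmonics $\pm1$, and its norm is at least $c\kappa|\beta_u|$. Indeed, $(\omega\cdot w)(b\cdot w+\gamma(|w|^2-3))$ is a collision invariant only if $b=0$ and $\gamma=0$. The third consists of the harmonics $0$ and $\pm2$, and the latter have norm $c\kappa^2|a_u|$ with $c>0$. Therefore
\[
\kappa|\beta_u|+\kappa^2|a_u|\le Co+C\kappa d.
\]
Finally, $|u''|_-=|e^{i\kappa\omega\cdot w}u''|_-$ and $|Pe^{i\kappa\omega\cdot w}u''|_-\le C\kappa|u''|_-$. With~\eqref{Tay} this gives
\[
|u''|_-\le Co+C\big(\kappa|\beta_u|+\kappa^2|a_u|\big)+C\kappa d.
\]
So $d\le Co+C\kappa d$, and we fix $\kappa_0$ small.
\end{proof}

\begin{lem}\label{L:diss}
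There is $c_1>0$ such that, if $\vartheta+\tn f\le c_1|p|^{-1}$ on an interval $J$ of length $\ell$, then
\begin{equation}\label{diss}
\int_J\cD^2dt\le C|p|^2\int_J(X^2+\vartheta^2)\,dt.
\end{equation}
\end{lem}

\begin{proof}
For $n\ne0$ let $X_n=|(I-P)e^{i\kappa_t\cdot w}\hat h(n)|_+$. Let $u_t$ be the free solution of Lemma~\ref{L:obs} which equals $\hat h(n)$ at the left end of $J$. By~\eqref{heq} and~\eqref{LG},
\[
\sup_J|\hat h(n)-u_t|_-^2\le C\ell\int_J\big(X_n^2+|\hat{\mathcal F}(n)|_-^2\big)dt.
\]
Both $d_n(\cdot)$ and $|(I-P)e^{i\kappa_t\cdot w}\cdot|_-$ are bounded by $C|\cdot|_-$. So Lemma~\ref{L:obs} gives
\[
\int_Jd_n(\hat h(n))^2dt\le C\ell^2\int_J\big(X_n^2+|\hat{\mathcal F}(n)|_-^2\big)dt.
\]
Note that $\hat\bU(n)=P\hat h(n)$ if $n\cdot p=0$, and $\hat\bU(n)=0$ otherwise. Writing $Sr=(I-P)Sh-(I-P)S\bU+PSr$ and using~\eqref{Tay}, we also have
\[
|\hat r(n)|_+\le X_n+Cd_n(\hat h(n)).
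\]

For $n=0$ we have $\hat r(0)=(I-P)\hat h(0)$, which is controlled by $X$. By~\eqref{norm}, the total mass, momentum and energy of $\sqrt\mu f$ are $O(\vartheta)$. Hence $|\hat a(0)|\le C\vartheta$. Moreover
\[
\int M\,(w,|w|^2-3)\,dw=(1+a)\Psi(\beta),
\]
where $\Psi(0)=0$ and $\Psi'(0)$ is invertible. Integration in $x$ gives $|\hat\beta(0)|\le C\vartheta+C\|U\|\|\beta\|$. Thus $\ep|\hat\beta(0)|\le C\vartheta+C\tn h\,\cD$.

Sum over $n$ with the weight $\lr n^4$, and bound $\mathcal F$ by Lemma~\ref{L:null}. The result is
\[
\int_J\cD^2dt\le C\ell^2\int_J\big(X^2+\vartheta^2+(\tn h^2+\vartheta^2)\cD^2\big)dt.
\]
The last term is absorbed if $c_1$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
\begin{proof}
Let $c_2>0$ be small and put $\lambda=c_2\ep^4|p|^{-2}$. Suppose that~\eqref{sys} has a solution on $[0,T]$ with
\begin{equation}\label{boot}
\vartheta+\tn f\le c_2|p|^{-2}.
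\end{equation}
Define
\[
Y^2=\delta^2+\sup_{t\le T}e^{2\lambda t}\tn h^2+\int_0^Te^{2\lambda t}X^2dt.
\]
We claim that
\begin{equation}\label{DY}
\int_0^Te^{2\lambda t}\cD^2dt\le C|p|^2Y^2.
\end{equation}
If $T<\ell$, this follows from the second inequality in~\eqref{comp}. Otherwise cover $[0,T]$, with multiplicity at most two, by subintervals of length $\ell$. The weight varies by a bounded factor on each of them, and~\eqref{diss} and~\eqref{theta} give the claim.

Multiply~\eqref{energy} by $e^{2\lambda t}$ and integrate, recalling that $h(0)=0$. By~\eqref{comp}, the additional term $2\lambda\tn h^2$ is at most $Cc_2|p|^{-2}\cD^2$. Using~\eqref{theta}, \eqref{boot} and~\eqref{DY}, we arrive at
\[
Y^2\le Cc_2Y^2+C|p|\delta Y.
\]
For small $c_2$ this gives $Y\le C|p|\delta$, and so
\begin{equation}\label{final}
\vartheta(t)+\tn{f(t)}\le C|p|\delta e^{-\lambda t}\qquad\text{on }[0,T].
\end{equation}

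If $\delta\le\delta_0|p|^{-3}$ with $\delta_0$ small, \eqref{loc} and~\eqref{final} show that the solution extends to $[0,T+1]$ and satisfies~\eqref{boot} there. By induction it is global, and~\eqref{final} holds for all $t$.

The function $\tilde F=\mu+W+\sqrt\mu f$, in the original variables, solves~\eqref{E}, and
\[
\int\lr v^3\|\tilde F-\mu\|_H\,dv\le C(\vartheta+\tn f).
\]
By Lemma~\ref{L:local}(c) it coincides with the smooth solution $F$. Hence $\rho_2[F]$ is bounded, and $F$ is global by Lemma~\ref{L:local}(b).
\end{proof}

\section{Back to large data}

\subsection{The strong field limit}

\begin{prop}\label{P:avg}
Let $g$ be as in Proposition~\ref{P:limit}, and let $T<\infty$. For $B$ large, the solution $F$ of~\eqref{E} exists on $[0,T]$ and is bounded in $\sS$ uniformly in $B$. Moreover
\[
\big\|F(T,x,v)-g(T,x,O_T^{-1}v)\big\|_{12,H}\to0\qquad\text{as }B\to\infty.
\]
\end{prop}

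\begin{proof}
Put $G(t,x,v)=g(t,x+\ep v\times\be,O_t^{-1}v)\ge0$. Then
\[
\cT_BG=Q(g,g)(t,x+\ep v\times\be,O_t^{-1}v).
\]
The function $g$ is bounded in $\sS$ on $[0,T]$, and $Q$ commutes with rotations. Hence the three functions
\[
\cT_BG-Q(G,G),\qquad G(0)-F_0,\qquad G-g(t,x,O_t^{-1}v)
\]
are $O(\ep)$ in every norm $\|\cdot\|_k$, uniformly on $[0,T]$.

Choose $A$ independent of $B$ with $\rho_2[G]\le A$ on $[0,T]$ and $\rho_2[F_0]\le A$. As long as $t\le T$ and $\rho_2[F]\le A+1$, Lemma~\ref{L:local}(b) bounds $F$ in $\sS$ independently of $B$. Lemma~\ref{L:local}(a), applied to $F-G$, then gives $\|F-G\|_{12}\le C\ep$. For large $B$ this implies $\rho_2[F]\le A+\frac12$.

By continuity, $F$ exists on $[0,T]$ and these bounds hold there. Interpolation with the bounds on higher derivatives in $x$ gives the convergence in $\|\cdot\|_{12,H}$.
\end{proof}

\subsection{Proof of Theorems~\ref{T2} and~\ref{T1}}

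\begin{proof}[Proof of Theorem~\ref{T2}]
For small $\delta_1$, \eqref{avg} and the embedding $H\subset L^\infty$ give $A_p\rho_0[F_0]>0$. A Maxwellian depends analytically on its moments, so
\[
\|\sM-\mu\|_{12,H}\le C\delta_1|p|^{-3}\le\tfrac13\delta_0|p|^{-3}.
\]
By Proposition~\ref{P:limit} there is $T$ with $\|g(T)-\sM\|_{12,H}\le\frac13\delta_0|p|^{-3}$. Both $\mu$ and this norm are invariant under rotations of $v$. Proposition~\ref{P:avg} therefore gives $B_0$ such that, for $B\ge B_0$, the solution exists on $[0,T]$ and
\[
\|F(T)-\mu\|_{12,H}\le\delta_0|p|^{-3}.
\]
The function $F(T)$ is non-negative, belongs to $\sS$ and satisfies~\eqref{norm}. Theorem~\ref{T3} continues the solution for all time. Together with the uniform bounds on $[0,T]$, it gives~\eqref{decay}. Uniqueness follows from Lemma~\ref{L:local}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The function $m_0=\int(F_0-\mu)(1,v,|v|^2)dv$ is smooth and has mean zero. The operator $A_p$ keeps exactly the Fourier modes with $n\cdot p=0$. For $p\in\mathcal P$, all such modes other than $n=0$ satisfy $|n|\ge|p|^{1/4}$. Thus
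\[
\|A_pm_0\|_H\le C|p|^{-4}\|m_0\|_{H^{18}}.
\]
So~\eqref{avg} holds for all but finitely many $p\in\mathcal P$, and Theorem~\ref{T2} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEP87} L. Arkeryd, R. Esposito and M. Pulvirenti, \emph{The Boltzmann equation for weakly inhomogeneous data}, Comm. Math. Phys. 111 (1987), 393--407.

\bibitem{BMN99} A. Babin, A. Mahalov and B. Nicolaenko, \emph{Global regularity of 3D rotating Navier--Stokes equations for resonant domains}, Indiana Univ. Math. J. 48 (1999), 1133--1176.

\bibitem{BE10} N. Ben Abdallah and R. El Hajj, \emph{Diffusion and guiding center approximation for particle transport in strong magnetic fields}, arXiv:1005.2890.

\bibitem{BCP06} A. Biryuk, W. Craig and V. Panferov, \emph{Strong solutions of the Boltzmann equation in one spatial dimension}, C. R. Math. Acad. Sci. Paris 342 (2006), 843--848.

\bibitem{BG12} M. Bostan and I. M. Gamba, \emph{Impact of strong magnetic fields on collision mechanism for transport of charged particles}, arXiv:1205.2327.

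\bibitem{Caf80} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{CP96} F. Castella and B. Perthame, \emph{Estimations de Strichartz pour les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I 322 (1996), 535--540.

\bibitem{Cer92} C. Cercignani, \emph{A remarkable estimate for the solutions of the Boltzmann equation}, Appl. Math. Lett. 5 (1992), no. 5, 59--62.

\bibitem{CDP21} T. Chen, R. Denlinger and N. Pavlovi\'c, \emph{Small data global well-posedness for a Boltzmann equation via bilinear spacetime estimates}, Arch. Ration. Mech. Anal. 240 (2021), 327--381.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{DHWY17} R. Duan, F. Huang, Y. Wang and T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. 225 (2017), 375--424.

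\bibitem{GMM17} M. P. Gualdani, S. Mischler and C. Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{Guo02} Y. Guo, \emph{The Vlasov--Poisson--Boltzmann system near Maxwellians}, Comm. Pure Appl. Math. 55 (2002), 1104--1135.

\bibitem{Har89} A. Haraux, \emph{Une remarque sur la stabilisation de certains syst\`emes du deuxi\`eme ordre en temps}, Portugal. Math. 46 (1989), 245--258.

\bibitem{HJ23} L.-B. He and J.-C. Jiang, \emph{On the Cauchy problem for the cutoff Boltzmann equation with small initial data}, J. Stat. Phys. 190 (2023).

\bibitem{HJKLP26} L.-B. He, J.-C. Jiang, J.-I. Kim, D. Lee and S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.

\bibitem{IS84} R. Illner and M. Shinbrot, \emph{The Boltzmann equation: global existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984), 217--226.

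\bibitem{JSWZZ26} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

\bibitem{Lio94} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. I}, J. Math. Kyoto Univ. 34 (1994), 391--427.

\bibitem{LYY04} T.-P. Liu, T. Yang and S.-H. Yu, \emph{Energy method for Boltzmann equation}, Phys. D 188 (2004), 178--192.

\bibitem{LR56} C. L. Longmire and M. N. Rosenbluth, \emph{Diffusion of charged particles across a magnetic field}, Phys. Rev. 103 (1956), 507--510.

\bibitem{OAI26} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint (2026), github.com/openai/math.

\bibitem{Uka74} S. Ukai, \emph{On the existence of global solutions of mixed problem for non-linear Boltzmann equation}, Proc. Japan Acad. 50 (1974), 179--184.

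\bibitem{Wyn23} D. Wynter, \emph{Global well-posedness and large data estimates for the 1D Boltzmann equation}, arXiv:2305.07626.

\bibitem{Zhu26} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}

\end{document}
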